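\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\def\ot{\otimes}\def\ra{\rightarrow}\def\a{\alpha}\def\s{\sigma}
\def\cO{\mathcal O}\def\cY{\mathcal Y}\def\cR{\mathcal R}
\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cD{\mathcal D}
\def\fg{\mathfrak g}\def\bY{\mathbf Y}\def\hX{\widehat X}
\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\NN{\mathbb N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}

\title{On the derived categories of adjoint varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use representations of Yangians to construct full strongly exceptional collections of homogeneous vector bundles on the adjoint varieties of types $D$ and $E$. For $E_8$ the collection has $240$ members. It follows that the complete flag variety of every semisimple complex group carries such a collection.
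\end{abstract}

\maketitle

\section{Minuscule and adjoint varieties}

Let $G$ be a simply connected simple complex group of type $A$, $D$ or $E$, with Lie algebra $\fg$, root system $\Phi$, rank $r\ge 2$ and Coxeter number $h$. A fundamental weight $\varpi=\omega_k$ defines a variety $X=G/P_k$, whose homogeneous coordinate ring is $R=\bigoplus_{m\ge0}V_{m\varpi}$. Put $n=\dim X$ and $d=(\varpi,2\rho)$. We consider two cases.

\smallskip\noindent{\it The minuscule case}. The weight $\varpi$ is minuscule. Then $n=d$ and $\omega_X=\cO(-h)$. The Cayley plane is an example.

\smallskip\noindent{\it The adjoint case}. The type is $D$ or $E$, and $\varpi$ is the highest root. Then $X$ is the closed orbit in $\mathbb P\fg$, and
$$n=d-1=2h-3,\qquad \omega_X=\cO(1-h).$$
For $E_6,E_7,E_8$ the dimension is $21,33,57$, and K-theory has rank $72,126,240$.

\smallskip
Every $G/P$ is expected to have a full exceptional collection of vector bundles, see \cite{KP}. Full exceptional collections of {\it complexes} always exist, by Samokhin and van der Kallen \cite{SK}. For bundles, much is known about classical groups \cite{Ka,KP,GN}, including the adjoint case in type $D$ \cite{KS}. Two varieties of type $F_4$ are treated in \cite{BKS,Sm}. In type $E$, the Cayley plane is treated in \cite{Ma,FM}, and a partial collection on the adjoint variety of $E_6$ appears in \cite{Bo}.

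We shall deal with the two cases above uniformly; the results are Theorems \ref{tmin}, \ref{tadj} and \ref{tflag}. The minuscule case is the model. There the Yangian of $\fg$ acts on the graded pieces of $R$, and its spectral parameters give the vanishings for which one would normally use Bott's theorem. In the adjoint case the Yangian acts on a noncommutative variety containing $X$ as a hyperplane section.

\section{Homogeneous bundles from the Yangian}

\subsection{Yangian modules}
Write $i\sim j$ for adjacent nodes of the Dynkin diagram, and let $\a_{i^*}=-w_0\a_i$. A {\it vertex} is a pair $x=(i,p)$, where the integer $p$, the {\it time} of $x$, has the parity of the distance from $i$ to $k$. We put $x+2m=(i,p+2m)$ and $x^\pm=(i^*,p\pm h)$.

Let $[p]$ be the set of vertices of time at most $p$. A {\it stage} is a set $\s$ with $[p-1]\subset\s\subset[p]$ for some $p$. Its translates $\s^\pm$ are again stages. A {\it step} is a pair of stages $\s$ and $\s'=\s\sqcup\{x\}$. Two nested stages are joined by a chain of steps.

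Define Weyl group elements $w_\s$ and roots $\beta_x$ by $w_{[0]}=1$ and, for each step with $x=(i,p)$,
$$w_{\s'}=w_\s s_i,\qquad \beta_x=w_\s\a_i .$$
It is classical that a chain from $\s$ to $\s^+$ gives a reduced expression of $w_0$. So $w_{\s^+}=w_\s w_0$ and $\beta_{x^+}=-\beta_x$. The roots $\beta_x$, $x\in\s^+\setminus\s$, enumerate the positive system $w_\s\Phi^+$ in a {\it convex} order: if the sum of two of them is a root, it comes between them. Moreover
\begin{equation}\label{mesh}
\beta_{i,p-1}+\beta_{i,p+1}=\sum_{j\sim i}\beta_{j,p}.
\end{equation}

The Yangian $\bY$ is a Hopf algebra generated by $\fg$ and a second copy $J(\fg)$ of the adjoint representation. If $\Omega$ is the Casimir tensor, then $\Delta J(\xi)-J(\xi)\ot1-1\ot J(\xi)$ is a multiple of $[\xi\ot1,\Omega]$. The shift automorphisms fix $\fg$ and add to $J(\xi)$ a multiple of $\xi$. We use the coproduct opposite to that of \cite{GW}.

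A monomial $m$ in variables $Y_x$ defines a finite dimensional simple $\bY$-module $L(m)$. We put $V_x=L(Y_x)$. For a set $S$ of vertices, $\cY(S)$ is the category of finite dimensional modules whose constituents $L(m)$ only involve the $Y_x$ with $x\in S$. We need the following facts.

\begin{itemize}
\item[(Y1)] The $q$-character $\chi$ is a ring homomorphism from the Grothendieck ring to $\ZZ[Y_x^{\pm1}]$. On simple modules it agrees with that of the quantum loop algebra \cite{GTL}, so results on characters of the latter apply. The monomials of $\chi(L(m))$ are $m$, which occurs once, and products of $m$ by inverses of the elements
$$A_{i,p}=Y_{i,p-1}Y_{i,p+1}\prod_{j\sim i}Y_{j,p}^{-1}.$$
\item[(Y2)] Let $W_{i,[p,q]}=L(Y_{i,p}Y_{i,p+2}\cdots Y_{i,q})$ be a Kirillov--Reshetikhin module. All its monomials except the highest one involve $A_{i,q+1}^{-1}$. The classes of these modules satisfy the $T$-system \cite{N1}
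$$W_{i,[p,q-2]}W_{i,[p+2,q]}=W_{i,[p,q]}W_{i,[p+2,q-2]}+\prod_{j\sim i}W_{j,[p+1,q-1]}.$$
\item[(Y3)] If no variable of $m$ is later than a variable of $m'$, then $L(m)\ot L(m')$ is generated by its highest weight vector \cite{GW}. Hence it has a unique simple quotient, its {\it head} $L(mm')$.
\item[(Y4)] Let $M^\vee$ be the dual for which the evaluation $M\ot M^\vee\ra\CC$ is $\bY$-linear. Then $L(m)^\vee$ is obtained by replacing each $Y_x$ in $m$ by $Y_{x^-}$ \cite{CP}.
\item[(Y5)] As a $\fg$-module, $W_{k,[2,2m]}$ is $V_{m\varpi}$ in the minuscule case, and $\bigoplus_{j=0}^mV_{j\varpi}$ in the adjoint case \cite{Ch}.
\end{itemize}

We recall three consequences of (Y1), following Hernandez and Leclerc \cite{HL}. First, if $S$ is a stage or the complement of a stage, then $\cY(S)$ is closed under tensor products. Second, discarding the monomials which involve a variable outside $\s$ defines an injective ring homomorphism $\chi_\s$ on the Grothendieck ring of $\cY(\s)$. The discarded monomials are those involving some $A_{j,q}^{-1}$ with $(j,q+1)\notin\s$. Third, give $Y_x$ the {\it charge} $\beta_x$. By (\ref{mesh}) all the monomials of a simple module have the same charge. Charges add under tensor products and change sign under duality.

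\subsection{Some simple modules}
In this subsection, $\s'=\s\sqcup\{x\}$ is a step, $x=(i,p)$, and we write $V=V_x$, $Y=Y_x$, $\a=\a_i$. Note that $\chi_{\s'}(V)=Y$.

\begin{lemm}\label{sum}
Let $M=L(m)\in\cY(\s')$. Write $\chi_{\s'}(M)=\sum_{e\ge0}M_e$, where the degree of $M_e$ in $Y$ is that of $m$ minus $e$. Then
$$Y\sum_e eM_e=\sum_L n_L\,\chi_{\s'}(L).$$
Here $L$ runs over the constituents of $M\ot V$ other than the head, and $n_L$ is an integer at least equal to the multiplicity of $L$.
\end{lemm}

\proof We use the $(q,t)$-characters $[L]_t$, with the conventions of \cite[\S\S3,5]{HL}. They lie in a quantum torus and specialize to $\chi(L)$. Their coefficients on commutative monomials are invariant under $t\mapsto t^{-1}$. Their structure constants lie in $\NN[t^{\pm1/2}]$ \cite{VV}. Finally, take the time-ordered product of the $[V_y]_t$ over the variables of a monomial $m$. Once normalized, it equals $[L(m)]_t$ plus a combination of other simple classes with coefficients in $t^{-1}\NN[t^{-1}]$ \cite{N2}.

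No variable of $m$ is later than $x$. So the ordered product for $mY$ is the product of that for $m$ and of $[V]_t$. By positivity, the normalized product of $[M]_t$ and $[V]_t$, taken in the same order, is
$$[L(mY)]_t+\sum_Lc_L(t)[L]_t,\qquad c_L\in t^{-1}\NN[t^{-1}].$$
Now truncate at $\s'$. Among the surviving $A_{j,q}$, only $A_{i,p-1}$ involves $Y$. It commutes with $Y$ up to $t^{\pm2}$, and the others commute with $Y$. The truncated product is therefore $\sum_et^{\pm e}YM_e(t)$, where $M_e(t)=M_e(t^{-1})$ specializes to $M_e$. Differentiating at $t=1$ gives the formula with $n_L=-c_L'(1)\ge c_L(1)$, the sign being forced by positivity. \qed

\medskip
We fix a basis of $V_\varpi$. It contains a vector $v_\gamma$ for each $\gamma\in W\varpi$, and the Chevalley generators satisfy $f_iv_\gamma=v_{\gamma-\a_i}$ and $e_iv_{\gamma-\a_i}=v_\gamma$ whenever $(\gamma,\a_i)=1$. In the adjoint case it also contains vectors $v_1,\ldots,v_r$ of weight zero, with
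$$e_iv_j=\delta_{ij}v_{\a_i},\qquad f_iv_j=\delta_{ij}v_{-\a_i},\qquad
f_iv_{\a_i}=e_iv_{-\a_i}=u_i:=2v_i+\sum_{j\sim i}v_j.$$
This is the dual of Lusztig's canonical basis, see \cite{Ge}. In the subgroup $SL_2$ attached to $\a_i$, consider the matrices
$$B_i(\xi)=\begin{pmatrix}\xi&1\\-1&0\end{pmatrix},\qquad
T_i(\xi)=\begin{pmatrix}\xi&1\\0&\xi^{-1}\end{pmatrix}.$$
Fix an integer $a$ and suppose that $\s\supset[2a]$. Form the products
$$g_\s=\prod B_j([V_y]),\qquad T_\s=\prod T_j(Y_y)$$
over the vertices $y=(j,q)$ of $\s\setminus[2a]$, time increasing from left to right. Let $\varphi^\s(v)$ and $\nu^\s(v)$ be the coefficients of $v_\varpi$ in $g_\s v$ and $T_\s v$. The first is an element of the Grothendieck ring of $\cY(\s)$. For a basis vector $v$, the second is a Laurent polynomial with non negative coefficients.

The next lemma is a form of the discrete Miura transformation, whose relation with $q$-characters comes from \cite{FR}; see also \cite{FL,Ze}.

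\begin{lemm}\label{miura}
We have $\chi_\s\varphi^\s(v)=\nu^\s(v)$ and $\chi_{\s'}\varphi^\s(v)=\nu^\s(\exp(f_i/Y)v)$.
\end{lemm}

\proof Let $\Delta_j(g)$ be the highest matrix coefficient of $g$ in $V_{\omega_j}$. It is unchanged when $g$ is multiplied on either side by some $B_l$, $l\ne j$. The block of $g$ on the two highest weight spaces of $V_{\omega_j}$ has determinant $\prod_{l\sim j}\Delta_l(g)$. For $B=B_j(\xi)$ and $B'=B_j(\xi')$, a computation with $2\times2$ matrices then gives
$$\Delta_j(Bg)\Delta_j(gB')=\Delta_j(BgB')\Delta_j(g)+\prod_{l\sim j}\Delta_l(g).$$
Compare with the $T$-system. By induction, the value of $\Delta_j$ on a product of consecutive factors of $g_\s$ is the class of the Kirillov--Reshetikhin module formed from the vertices $(j,q)$ in that product. If the product is a final segment of $g_\s$, then $\chi_\s$ sends this class to its highest monomial, by (Y2).

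Apply $\chi_\s$ to all coefficients. We claim that each final segment $g$ of $g_\s$ equals $uT$, with $u$ lower unipotent and $T$ the corresponding segment of $T_\s$. Assume this for $g$, and let $B_j(\xi)$ be the preceding factor, attached to a vertex $y$. Write $u=u'\exp(cf_j)$, with $u'$ in the unipotent radical of the negative minimal parabolic attached to $j$. This radical is normalized by $B_j(\xi)$, so
$$B_j(\xi)g=u''B_j(\xi+c)T$$
with $u''$ lower unipotent. Applying $\Delta_j$ gives $\xi+c=Y_y$. The claim follows, since $T_j(\xi)=\exp(f_j/\xi)B_j(\xi)$.

The claim gives the first formula. The second follows from the first one for $\s'$, since $\varphi^\s(v)=\varphi^{\s'}(B_i([V])^{-1}v)$. \qed

\medskip
Write $\varphi=\varphi^\s$ and $\varphi'=\varphi^{\s'}$, so that $\varphi'(v)=\varphi(B_i([V])v)$. For $(\gamma,\a)\ge0$ this gives $\varphi'(v_{s_i\gamma})=\varphi(v_\gamma)$. For $(\gamma,\a)=1$ it also gives
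\begin{equation}\label{k1}
\varphi(v_\gamma)[V]=\varphi'(v_\gamma)+\varphi(v_{\gamma-\a}).
\end{equation}
In the adjoint case $B_i(\xi)$ fixes $v_j$ for $j\ne i$, sends $v_i$ to $\xi v_\a-v_i-\sum_{j\sim i}v_j$, and sends $v_\a$ to $\xi^2v_\a-\xi u_i+v_{-\a}$. So there is a class $C$ such that
\begin{gather}
\varphi(v_\a)[V]=\varphi'(v_i)+\sum_{j\sim i}\varphi(v_j)+\varphi(v_i),\label{k2}\\
\varphi(v_i)[V]=C+\varphi(v_{-\a}),\qquad \varphi'(v_i)[V]=\varphi'(v_\a)+C.\label{k3}
\end{gather}

\begin{prop}\label{simple}
The classes $\varphi^\s(v)$, for $v$ a basis vector, and the classes $C$ are zero or classes of simple modules. In each of the identities (\ref{k1}), (\ref{k2}), (\ref{k3}), the first term on the right is the head of the tensor product on the left.
\end{prop}

\proof We argue by induction, starting from $\s=[2a]$. Write $\nu=\nu^\s$, which does not involve $Y$.

For $(\gamma,\a)=1$, Lemma \ref{miura} gives
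$$\chi_{\s'}\varphi(v_\gamma)=\nu(v_\gamma)+Y^{-1}\nu(v_{\gamma-\a}),\qquad
\chi_{\s'}\varphi(v_{\gamma-\a})=\nu(v_{\gamma-\a}).$$
If $\varphi(v_\gamma)=0$, all the terms of (\ref{k1}) vanish. Otherwise, by Lemma \ref{sum}, the only constituent of $\varphi(v_\gamma)[V]$ besides the head is $\varphi(v_{\gamma-\a})$, with multiplicity one (or there is none, if this class is zero). So the head is $\varphi'(v_\gamma)$.

In the adjoint case we have in the same way
\begin{align*}
\chi_{\s'}\varphi(v_\a)&=\nu(v_\a)+Y^{-1}\nu(u_i)+Y^{-2}\nu(v_{-\a}),\\
\chi_{\s'}\varphi(v_i)&=\nu(v_i)+Y^{-1}\nu(v_{-\a}),
\end{align*}
and $\chi_{\s'}\varphi(v)=\nu(v)$ for $v=v_{-\a}$ or $v_j$, $j\ne i$. If $\varphi(v_\a)=0$, all the terms of (\ref{k2}) and (\ref{k3}) vanish, by positivity.

Otherwise, apply Lemma \ref{sum} to $\varphi(v_\a)$. It gives
$$\sum n_L[L]=2\varphi(v_i)+\sum_{j\sim i}\varphi(v_j).$$
The non zero $\varphi(v_l)$ are pairwise distinct: by induction, the highest monomial of $\varphi(v_l)$ has a unique latest variable, which is of the form $Y_{l,q}$. So the non zero $\varphi(v_j)$, $j\sim i$, occur once in $\varphi(v_\a)[V]$, and $\varphi(v_i)$, if non zero, occurs once or twice.

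It cannot occur twice. Indeed $\nu(v_i)\ne0$ implies $\nu(v_{-\a})\ne0$, since $v_i$ can only be raised to $v_\a$, by a factor $T_i$, and such a factor also raises $v_{-\a}$ to $v_\a$. Now $\chi_{\s'}\varphi(v_i)$ and $Y\chi_{\s'}\varphi(v_\a)$ have the same non zero part of negative degree in $Y$. So the multiplicity is one, and the head is $\varphi'(v_i)$.

Next, Lemma \ref{sum} applied to $\varphi(v_i)$ shows that $C$ is the head of $\varphi(v_i)[V]$; if $\varphi(v_i)=0$, then $C=0$. In both cases $\chi_{\s'}(C)=Y\nu(v_i)$. Finally $\chi_{\s'}\varphi'(v_i)=Y\nu(v_\a)+\nu(v_i)$, so Lemma \ref{sum} applied to $\varphi'(v_i)$ gives $\sum n_L[L]=C$. The head of $\varphi'(v_i)[V]$ is therefore $\varphi'(v_\a)$. \qed

\medskip
In every case the highest monomial of $\varphi'(v)$ is a power of $Y$ times that of $\varphi(\tilde v)$, where $\tilde v$ is the basis vector at the top of the $\a$-string through $v$. Going backwards we reach $v_\varpi$ at some stage $[2c]$, which can be chosen independently of $a\ll0$. So for $a\ll0$ we have
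\begin{equation}\label{basic}
\varphi^\s(v)=[L(Y_{k,2a+2}Y_{k,2a+4}\cdots Y_{k,2c}\cdot m)],
\end{equation}
where $m$ is independent of $a$ and involves only times greater than $2c$. The classes $C$ have the same form. By induction on the steps, if $v$ has weight $\mu$, then $\varphi^\s(v)$ has charge $w_{[2a]}\varpi-w_\s\mu$.

\subsection{Equivariant sheaves}
For $a\le b$ let $A(a,b)=W_{k,[2a+2,2b]}$. By (Y3) there is a unique $\bY$-linear map $A(a,b)\ot A(b,c)\ra A(a,c)$ respecting highest weight vectors. It is surjective. It is also associative, because two maps from a tensor product of simple modules to the simple module of the same highest weight coincide as soon as they agree on the highest weight vector. The shift automorphisms identify all the $A(a,a+m)$ with one $\fg$-module $A_m$. We get a graded algebra $A=\bigoplus A_m$, generated in degree one. In the minuscule case $A=R$.

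\begin{lemm}\label{eta}
In the adjoint case write $A_1=\fg\oplus\CC\eta$, with $\eta$ invariant under $\fg$. Then $\eta$ is central, is not a zero divisor, and $A/\eta A=R$.
\end{lemm}

\proof We have $J(\xi)\eta=\kappa\xi$ for $\xi\in\fg$, where $\kappa\ne0$ because $A_1$ is simple. Shifts do not change $\kappa$. Let $e\in\fg$ be a highest root vector. On a tensor product of copies of $\eta$ and $e$, the cross terms of the coproduct of $J(e)$ vanish, because $\eta$ is invariant and $3\varpi$ is not a weight of $\fg\ot\fg$. Also $J(e)e=0$. So a suitable power of $J(e)$ sends any word of length $m$ in $\eta$ and $e$ to a non zero multiple of $e^m$. All these words are therefore non zero in $A$.

By (Y5), $\eta e$ and $e\eta$ are proportional. They have the same non zero image under $J(e)$, so they are equal. By $\fg$-equivariance $\eta$ is central. Since $\eta^{m-j}e^j$ generates $V_{j\varpi}\subset A_m$, multiplication by $\eta$ is injective with cokernel $\bigoplus V_{m\varpi}$. The product induced on this cokernel is the Cartan product. \qed

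\medskip
By a {\it sheaf on} $\hX$ we mean a finitely generated graded left $A$-module, modulo the finite dimensional ones. We write $F_a$ for the component of degree $-a$. In the minuscule case $\hX=X$. In the adjoint case $\eta=0$ defines an embedding $\iota:X\ra\hX$. We denote the restriction of $F$ to $X$ by $\bar F$.

The ring $R$ is Gorenstein, so $A$ is noetherian and Artin--Schelter Gorenstein. By \cite{AZ,YZ}, Serre's finiteness and vanishing theorems hold on $\hX$, and composition gives perfect pairings
\begin{equation}\label{serre}
\Ext^{d-m}(\cO(c+h),F)\ot\Ext^m(F,\cO(c))\ra\Ext^d(\cO(c+h),\cO(c))=\CC.
\end{equation}
Ext groups without a subscript are always taken on $\hX$.

A sheaf $F$ is {\it equivariant} if the $F_a$ are $\bY$-modules and the maps $A(a,b)\ot F_b\ra F_a$ are $\bY$-linear. For example $\cO(b)$ is equivariant, with components $A(a,b)$. If $F$ is equivariant, so are $F\ot M$, for $M$ a finite dimensional $\bY$-module, and $F(1)$, where the twist shifts all times by $2$.

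For equivariant $F$ and $F'$, the {\it ordinary} groups $\Ext^m(F,F')$ are $\bY$-modules. Indeed they are the direct limits, for $a_0\ra-\infty$, of the Ext groups of graded modules from $\bigoplus_{a\le a_0}F_a$ to $F'$ \cite{AZ}. An equivariant module $K$ is a quotient of a finite sum of modules $\cO(a)\ot K_a$. Iterating gives equivariant free resolutions, and the space of graded maps from $\cO(a)\ot M$ to $F'$ is the $\bY$-module $M^\vee\ot F'_a$. This structure is compatible with equivariant morphisms and exact sequences, and $\Ext^m(F,F'\ot M)=\Ext^m(F,F')\ot M$.

\begin{lemm}\label{bundle}
Restriction to $X$ is exact on equivariant sheaves, and sends a non zero one to a non zero homogeneous vector bundle. If $F$ is equivariant, then $\Ext^m(\cO(c),F)=0$ for $m\ne d$ and $c\gg0$.
\end{lemm}

\proof The coherent sheaf $\bar F$ is $G$-equivariant, hence locally free. This settles the minuscule case. In the adjoint case we use the following remark. Given a $\bY$-linear map $A(a,b)\ot M\ra M'$, the induced map $A(a,b)\ra\Hom_\CC(M,M')$ is zero or injective, since $A(a,b)$ is simple.

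If $\eta^sv=0$, then $\eta^{s+1}J(\xi)v=-(s+1)\kappa\,\xi\eta^sv=0$, where $\xi$ on the right is seen in $A_1$. So the $\eta$-torsion of $F$ is an equivariant submodule. It is killed by some $\eta^s$, hence by $A_s$ according to the remark, and it is zero as a sheaf. Thus restriction is exact, and we have a sequence (which is not equivariant)
$$0\ra F(-1)\stackrel{\eta}{\ra}F\ra\iota_*\bar F\ra0 .$$
If $\bar F=0$, the $F_a$ have bounded dimension. By the remark, $A_s$ acts by zero for $s\gg0$, and $F=0$.

Let $m<d$ and $H_c=\Ext^m(\cO(c),F)$. For $c\gg0$ the bundle $\bar F(-c)$ has cohomology only in degree $d-1$, so $\eta:H_{c+1}\ra H_c$ is injective. The $H_c$ then have bounded dimension. By the remark the map $A(c,c+s)\ot H_{c+s}\ra H_c$ vanishes for $s\gg0$, and $H_{c+s}=0$. For $m>d$ use (\ref{serre}). \qed

\medskip
In particular equivariant sheaves have finite length. In the adjoint case any two of them give a triangle
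\begin{equation}\label{res}
\RHom(F,F'(-1))\ra\RHom(F,F')\ra\RHom_X(\bar F,\bar F').
\end{equation}

By (Y3), a family of simple modules of the form (\ref{basic}), indexed by $a\le c$, is a simple equivariant sheaf, generated by its component of index $c$.

\medskip\noindent{\it Definition}. Let $F^\s(v)$ be the equivariant sheaf whose components are the modules (\ref{basic}). These are the {\it sheaves of stage} $\s$. If $v$ has weight $\mu$, the charge of $F=F^\s(v)$ is $z(F)=-w_\s\mu$.

\medskip
Thus $F^{[2c]}(v_\varpi)=\cO(c)$ and $F^{\s+2}(v)=F^\s(v)(1)$. The component $F_a$ has charge $z(F)-z(\cO(a))$. For a step with $x=(i,p)$, we have $F^{\s'}(v_{s_i\gamma})=F^\s(v_\gamma)$ if $(\gamma,\a_i)\ge0$. In the adjoint case we put
$$E_x=F^\s(v_{\a_i})=F^{\s'}(v_{-\a_i}),\qquad M_x=F^{\s'}(v_i),$$
and we let $C_x$ be the sheaf defined by the classes $C$. These depend only on $x$. We have $z(E_x)=-\beta_x$ and $z(M_x)=0$. The sheaf $M_x$ belongs to every stage which contains $x$ but not $x+2$.

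\begin{prop}\label{seq}
For each step with $x=(i,p)$, and $(\gamma,\a_i)=1$, there is an equivariant exact sequence
\begin{equation}\label{s1}
0\ra F^\s(v_{\gamma-\a_i})\ra F^\s(v_\gamma)\ot V_x\ra F^{\s'}(v_\gamma)\ra0.
\end{equation}
In the adjoint case there is also an equivariant exact sequence
\begin{equation}\label{s2}
0\ra F^\s(v_{-\a_i})\ra M_{x-2}\ot V_x\ra M_x\ot V_x\ra F^{\s'}(v_{\a_i})\ra0.
\end{equation}
Moreover $M_x$ is the only simple quotient of $E_x\ot V_x$, whose other composition factors are $M_{x-2}$ and the $M_{j,p-1}$ for $j\sim i$, each taken once.
\end{prop}

\proof Let $K=F\ot V_x$ be the sheaf corresponding to the left hand side of one of the identities (\ref{k1}), (\ref{k2}), (\ref{k3}). By (Y3), taking the heads of the components gives its unique simple quotient.

Let $S$ be any composition factor of $K$, and $L$ a simple submodule of $S_b$, for some $b\ll0$. By Proposition \ref{simple}, $L\simeq F'_b$ for one of the sheaves $F'$ on the right hand side. The submodule of $S$ generated by $L$ equals $S$ as a sheaf. Its components are non zero quotients of the $A(a,b)\ot L$, so they map onto the heads $F'_a$, compatibly with the action of $A$. Hence $S\simeq F'$. The multiplicities can be read on one component.

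This gives (\ref{s1}) and the last assertion. It also gives two short exact sequences involving $C_x$, which we splice to get (\ref{s2}). \qed

\medskip
So the sheaves of stage $\s'$ are obtained from those of stage $\s$ by tensoring with $V_x$, and taking extensions and cokernels of injections. Those of stage $\s$ are obtained from those of stage $\s'$ by tensoring with $V_x$ and using short exact sequences.

\subsection{A vanishing theorem}
The following statement is our replacement for Bott's theorem.

\begin{theo}\label{window}
Let $F$ and $F'$ be sheaves of stages $\s$ and $\tau$. Every constituent $L(m)$ of $\Ext^*(F,F')$ has charge $z(F')-z(F)$, and $m$ only involves vertices in the symmetric difference of $\s^-$ and $\tau$.
\end{theo}

\proof Compute the Ext groups with the resolutions described above, for $a_0\ll0$. In each term $\cO(a)\ot M$, the module $M$ belongs to $\cY(\s)$ and has charge $z(F)-z(\cO(a))$. So $M^\vee\ot F'_a$ belongs to $\cY(\s^-\cup\tau)$ and has charge $z(F')-z(F)$.

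It remains to show that no vertex of $\lambda=\s^-\cap\tau$ occurs. For a stage $\pi$, write $\cY^\pi$ for the category attached to the complement of $\pi$. Say that an equivariant sheaf $K$ is {\it beyond} $\pi$ if $\Ext^*(\cO(c),K)\in\cY^\pi$ for all $c\gg0$.

\smallskip
{\it A sheaf of stage $\s$ is beyond $\s$}. Fix $c$ with $\s\subset[2c]$. Up to twist there are finitely many sheaves $F^\pi(v)$. So if $K$ is of a sufficiently late stage, Serre vanishing gives $\Ext^*(\cO(c),K)=K_c$, which lies in $\cY^{[2c]}\subset\cY^\s$. Now go back step by step to $\s$, using Proposition \ref{seq}. Only modules $V_x$ with $x\notin\s$ appear, and the claim follows. In particular $F$ is beyond $\lambda^+$ and $F'$ is beyond $\lambda$.

\smallskip
{\it If $K$ is beyond $\lambda$, then $\Ext^*(F,K)\in\cY^\lambda$}. For $c\gg0$, (\ref{serre}) and Lemma \ref{bundle} show that $\Ext^{>0}(F,\cO(c))=0$, and that
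$$\Hom(F,\cO(c))=\Ext^d(\cO(c+h),F)^\vee\in\cY^\lambda .$$
In the same way $\Hom(K,\cO(c))=U_c^\vee$, with $U_c=\Ext^d(\cO(c+h),K)\in\cY^\lambda$. Coevaluation gives equivariant maps $K\ra\cO(c)\ot U_c$.

Fix a large $c_0$, and let $K_0$ be the intersection of their kernels for $c\ge c_0$. Since $K$ has finite length, finitely many $c$ suffice to cut out $K_0$. For $c\gg0$ the restriction map $\Hom(K,\cO(c))\ra\Hom(K_0,\cO(c))$ is zero. It is also onto, because $\Ext^1(K/K_0,\cO(c))=0$. By (\ref{serre}) and Lemma \ref{bundle}, $K_0(-c)$ is acyclic for $c\gg0$. So is $\bar K_0(-c)$, and hence $K_0=0$.

We get an equivariant exact sequence, with a finite sum in the middle,
$$0\ra K\ra\bigoplus_c\cO(c)\ot U_c\ra K'\ra0 .$$
The sheaf $K'$ is again beyond $\lambda$, since the other two are. Now $\Hom(F,K)$ embeds in $\bigoplus\Hom(F,\cO(c))\ot U_c\in\cY^\lambda$, and for $m>0$ the module $\Ext^m(F,K)$ is a quotient of $\Ext^{m-1}(F,K')$. We conclude by induction on $m$. \qed

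\begin{coro}\label{van}
Let $F$ and $F'$ be of stages $\s$ and $\tau$. Suppose that $\s^-\subset\tau\subset\s$, respectively $\s^{--}\subset\tau\subset\s^-$. Let $\Pi$ be the positive system
$$\{\beta_x,\ x\in\s\setminus\s^-\}=-w_\s\Phi^+,\quad\text{respectively}\quad\{\beta_x,\ x\in\s^-\setminus\s^{--}\}=w_\s\Phi^+.$$
If $z(F')-z(F)\notin\NN\Pi$, then $\Ext^*(F,F')=0$. If $z(F')=z(F)$, then $\bY$ acts trivially on $\Ext^*(F,F')$.
\end{coro}

\proof The first claim is immediate. In the second case all the constituents are trivial. So $\fg$ acts by zero, and so does $J(\fg)=[\fg,J(\fg)]$. \qed

\medskip
In particular, morphisms between two sheaves of the same stage and charge are equivariant. These sheaves being simple, we get $\Hom(F,F)=\CC$, and $\Hom(M_y,M_x)=0$ for distinct $M_x,M_y$ of the same stage.

\section{Exceptional sequences}

\subsection{Exceptional bundles}
An object $F$ is {\it exceptional} if $\RHom(F,F)=\CC$. A sequence of such objects is exceptional if $\RHom$ vanishes from later terms to earlier ones. It is {\it strongly exceptional} if moreover no two terms have Ext groups in non zero degree, and {\it full} if it generates the derived category.

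\begin{lemm}\label{turn}
If $F=F^\s(v_\gamma)$, then $\Ext^m(F,F)\simeq\Ext^{m+d}(F,F(-h))$ for all $m$.
\end{lemm}

\proof Choose a chain of steps from $\s^{--}$ to $\s$, passing through $\s^-$. For $\tau$ in this chain, let $F_\tau$ be the sheaf of stage $\tau$ with charge $z=z(F)$. Thus $F_\s=F$ and $F_{\s^{--}}=F(-h)$.

Consider a step $\tau'=\tau\sqcup\{x\}$ and put $e=\max(0,(z,\beta_x))$. If $e=0$, then $F_{\tau'}=F_\tau$. If $e=1$ or $2$, then $F_\tau$ and $F_{\tau'}$ are the two ends of a sequence (\ref{s1}) or (\ref{s2}). Its inner terms are of the form $H\ot V_x$, where $H$ has stage $\tau$ or $\tau'$ and charge $z-\beta_x$. By Corollary \ref{van}, $\Ext^*(F,H)=0$. So in all cases
\begin{equation}\label{shift}
\Ext^m(F,F_{\tau'})\simeq\Ext^{m+e}(F,F_\tau).
\end{equation}
Along the chain $\beta_x$ runs once over $\Phi$, so the integers $e$ add up to $(\varpi,2\rho)=d$. \qed

\begin{lemm}\label{orth}
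In the adjoint case, let $x$ and $y$ have times $p$ and $q$, and let $M$ be a sheaf of charge zero.
\begin{enumerate}
\item $\Ext^*(E_y,E_x)=0$ if $x\ne y$ and $q-2h<p\le q$.
\item $\Ext^*(M,E_x)=0$ if $M$ is of stage $\s$ and $x\in\s\setminus\s^{--}$.
\item $\Ext^*(E_y,M)=0$ if $M$ is of a stage between $[q-1-h]$ and $[q-1]$.
\end{enumerate}
\end{lemm}

\proof We apply Corollary \ref{van}. For (1) take $\s=[q]$ and $\tau=[p]$. The charge is $\beta_y-\beta_x$, and $\beta_x\in\Pi$. If $p>q-h$, then $\beta_y$ is a simple root of $\Pi$, distinct from $\beta_x$. Otherwise $-\beta_y\in\Pi$. In neither case is the charge in $\NN\Pi$.

For (2) take for $\tau$ the stage at which $x$ is added, in a chain as in the previous proof. The charge is $-\beta_x\in-\Pi$. For (3) take $\s=[q-1]$. The charge is $\beta_y=-\beta_{y^-}\in-\Pi$. \qed

\begin{prop}\label{exc}
In the minuscule case the bundles $F^\s(v_\gamma)$ are exceptional. In the adjoint case $E_y$ and $\bar E_y$ are exceptional.
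\end{prop}

\proof In the minuscule case, Lemma \ref{turn} and Serre duality give
$$\Ext^m(F,F)\simeq\Ext^{m+n}(F,F\ot\omega_X)\simeq\Ext^{-m}(F,F)^*.$$
So these groups vanish for $m\neq0$, and we know that $\Hom(F,F)=\CC$.

In the adjoint case let $E=E_y$. By Lemma \ref{orth}, $\Ext^*(E,E(-j))=0$ for $0<j<h$. Using (\ref{res}) twice, and Lemma \ref{turn}, we get
$$\Ext_X^m(\bar E,\bar E)\simeq\Ext^m(E,E)\simeq\Ext^{m+d}(E,E(-h))\simeq\Ext_X^{m+n}(\bar E,\bar E(1-h)).$$
We conclude again by Serre duality on $X$. \qed

\begin{lemm}\label{strong}
In the minuscule case let $F$ be of stage $\s$. In the adjoint case let $F=E_y$, with $y$ of time $q$, and $\s=[q-1]$. Then $\Ext^{>0}(F,F')=0$ for every sheaf $F'$ of a stage containing $\s$.
\end{lemm}

\proof By Proposition \ref{seq} the vanishing passes from one stage to the next, so it suffices to treat stage $\s$. Choose a chain from $\s^-$ to $\s$. For $\tau$ in this chain put
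$$\ell_\tau(z)=\sum_{x\in\s\setminus\tau}\max(0,(z,\beta_x)).$$
Since $\ell_\s=0$, it is enough to show that $\Ext^m(F,F')=0$ whenever $F'$ is of stage $\tau$ and $m>\ell_\tau(z(F'))$.

For $\tau=\s^-$, Theorem \ref{window} gives the vanishing in all degrees unless $z(F')=z(F)$. In that case use (\ref{shift}) and Proposition \ref{exc}.

Now consider a step $\tau'=\tau\sqcup\{x\}$, and let $F'$ have stage $\tau'$ and charge $z$. Put $\beta=\beta_x$. If $z=0$, apply Lemma \ref{orth}(3). If $z\ne0$ and $(z,\beta)\le0$, then $F'$ is also of stage $\tau$, and $\ell_\tau(z)=\ell_{\tau'}(z)$. If $(z,\beta)=2$, use (\ref{s2}), Lemma \ref{orth}(3) and $\ell_\tau(z)=\ell_{\tau'}(z)+2$.

If $(z,\beta)=1$, use (\ref{s1}). We have $\ell_\tau(z)=\ell_{\tau'}(z)+1$ and $\ell_\tau(z-\beta)=\ell_{\tau'}(s_\beta z)$. So we need $\ell_{\tau'}(s_\beta z)\le\ell_{\tau'}(z)$. Let $\Sigma$ be the set of roots $\beta_u$, $u\in\s\setminus\tau'$. The roots $\delta\in\Sigma$ such that $s_\beta\delta\in\Sigma$ have the same total contribution to both sides. By convexity, any other $\delta\in\Sigma$ has $(\delta,\beta)=1$, and then $(s_\beta z,\delta)=(z,\delta)-1$. \qed

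\subsection{The residual category}
In this subsection we are in the adjoint case. We first need the extensions between the sheaves $M_x$.

\begin{lemm}\label{zig}
Let $x=(i,p)$. There are exact sequences
$$0\ra M_{x-2}\ra E_x\ot V_x\ra Q_x\ra0,\qquad
0\ra\bigoplus_{j\sim i}M_{j,p-1}\ra Q_x\ra M_x\ra0.$$
For $j\sim i$ the spaces $\Ext^1(M_x,M_{j,p-1})$ and $\Ext^1(M_{j,p-1},M_{x-2})$ are one dimensional, spanned by the classes which these sequences define. If $y$ also has time $p$, then $\Hom_X(\bar M_y,\bar M_x)=\delta_{xy}\CC$.
\end{lemm}

\proof By Lemma \ref{orth}(2), neither $M_x$ nor $M_{j,p-1}$ maps non trivially to $E_x\ot V_x$. So $M_{x-2}$ is a subsheaf, and we let $Q_x$ be the quotient.

Let $M$ have charge zero, and be of stage $[p-1]\cup\{x\}$ or $[p]$. Lemma \ref{orth}(2) gives
$$\Ext^1(M,M_{x-2})\simeq\Hom(M,Q_x).$$
The composition factors of $Q_x$ have the same stage and charge as $M$. So all morphisms between $M$ and $Q_x$, in either direction, are equivariant, and $\dim\Hom(M,Q_x)$ is at most the multiplicity of $M$ in $Q_x$. Also $\Hom(M_x,Q_x)=0$, since $Q_x$ has a unique simple quotient and is not simple. As $x$ is arbitrary, we conclude that for all $q$,
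\begin{gather*}
\Ext^1(M_{l,q},M_{i,q})=0\quad (l\ne i),\qquad \dim\Ext^1(M_{j,q+1},M_{i,q})\le1,\\
\Ext^1(M_{l,q+2},M_{i,q})=0 .
\end{gather*}

The first vanishing shows that the kernel of $Q_x\ra M_x$ is the direct sum of the $M_{j,p-1}$. If one of the extension classes in the statement were zero, there would be a non zero map $Q_x\ra M_{j,p-1}$ or $M_{j,p-1}\ra E_x\ot V_x$. The former would be equivariant and contradict Proposition \ref{seq}. The latter has already been excluded.

Finally, the last vanishing and (\ref{res}) show that $\Hom(M_y,M_x)$ surjects onto $\Hom_X(\bar M_y,\bar M_x)$. \qed

\medskip
By Lemma \ref{orth} and (\ref{res}), the bundles $\bar E_x$ whose times lie in a range of $2h-2$ consecutive integers form an exceptional sequence, when ordered by time. Let
$$\cR_c=\{K\in D^b(X):\ \RHom_X(K,\bar E_x)=0\ \text{ for } x\in[c]\setminus[c-2h+2]\}.$$
For the same reason $\bar M_x\in\cR_c$ when $x$ has time $c$ or $c-1$.

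Serre duality shows that $\cR_{c-1}$ and $\cR_c$ are the two orthogonals to the $\bar E_x$ of time $c$, inside the left orthogonal to those with $x\in[c-1]\setminus[c-2h+2]$. Mutation therefore identifies all the $\cR_c$ with one category $\cR$, in which each $\bar M_x$ is a well defined object. For $x=(i,p)$, Lemma \ref{zig} gives a triangle in $\cR$,
\begin{equation}\label{ar}
\bar M_x\ra\bigoplus_{j\sim i}\bar M_{j,p-1}[1]\ra\bar M_{x-2}[2].
\end{equation}
The mutations from $\cR_{c-2h+2}$ to $\cR_c$ do not change the morphisms from objects of $\cR_c$. Since $\bar M_x\ot\omega_X=\bar M_{x+2-2h}$, the Serre functor $\mathbb S$ of $\cR$ satisfies
\begin{equation}\label{sr}
\mathbb S\bar M_x\simeq\bar M_{x+2-2h}[2h-3].
\end{equation}

Let $\cD$ be the bounded derived category of representations of a Dynkin quiver of the type of $G$. We recall its structure from \cite{Ha}. Its indecomposable objects $D_x$ are indexed by our vertices. The Auslander--Reiten triangles are
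$$D_{i,p}\ra\bigoplus_{j\sim i}D_{j,p-1}\ra D_{i,p-2},$$
and we have $\mathbb SD_x=D_{x+2}[1]$ and $D_{x-2h}=D_x[2]$. Put $S_{i,p}=D_{i,p}[p]$. Then the $S_x$ satisfy the same formula (\ref{sr}) as the $\bar M_x$. Those of times $p$ and $p+1$ are the simple objects of a heart $\cH_p$, equivalent to the representations of a bipartite orientation of the diagram.

\begin{prop}\label{quiver}
There is a fully faithful exact functor $\Psi:\cD\ra\cR$ such that $\Psi(S_x)\simeq\bar M_x$ for all $x$.
\end{prop}

\proof The $D_x$ of times $0$ and $-1$ form a tilting object of $\cD$, whose endomorphism algebra is a path algebra without relations. Since $\cR$ has a dg enhancement, there is an exact functor $\Psi$ sending the arrows $D_{i,0}\ra D_{j,-1}$ to the maps $\bar M_{i,0}\ra\bar M_{j,-1}[1]$ of (\ref{ar}).

By Lemma \ref{zig}, the maps shared by two consecutive triangles (\ref{ar}) agree up to non zero scalars. Taking cones, we see by induction in both directions that $\Psi$ sends the Auslander--Reiten triangles to shifts of the triangles (\ref{ar}), up to such scalars. Thus $\Psi(S_x)\simeq\bar M_x$.

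The functor $\Psi$ has a right adjoint $\Psi^!$, since $\cD$ has a full exceptional collection. Fix $x$ of time $p$, and let $Z=\Psi^!\Psi S_x$. For any $y$ we have
$$\Hom^m(S_y,Z)=\Hom^m_\cR(\bar M_y,\bar M_x).$$
By (\ref{sr}), $\Psi\mathbb S^{-1}S_y\simeq\mathbb S^{-1}\bar M_y$. Serre duality in $\cD$ and in $\cR$ then gives
$$\Hom^m(Z,S_y)\simeq\Hom^{-m}(\mathbb S^{-1}S_y,Z)^*\simeq\Hom^m_\cR(\bar M_x,\bar M_y).$$
If $y$ has time $p-1$, $p$ or $p+1$, the two bundles $\bar M_x$ and $\bar M_y$ lie in a common $\cR_c$, so these groups vanish for $m<0$. Hence $Z$ belongs to both $\cH_{p-1}$ and $\cH_p$.

The class of $Z$ is thus a non negative combination of the simple classes of either heart. Since
$$[S_{j,p+1}]=-[S_{j,p-1}]-\sum_{l\sim j}[S_{l,p}],$$
it only involves the $S_y$ of time $p$. These have no extensions between them, so $Z$ is a direct sum of such $S_y$. By the last claim of Lemma \ref{zig}, $Z\simeq S_x$. The unit $S_x\ra Z$ is non zero because $\bar M_x\ne0$, so it is an isomorphism. Therefore $\Psi$ is fully faithful. \qed

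\begin{lemm}\label{gen}
The sheaves $E_x$ of times $1-h,\ldots,h$ and the sheaves $M_x$ of times $-1$ and $0$ generate a triangulated category which contains all the $\cO(c)$.
\end{lemm}

\proof By Proposition \ref{seq}, all stages generate the same triangulated category, and it contains the $\cO(c)$. So we have to generate the sheaves of stage $[0]$ with non zero charge. These charges are the $-\beta_y$, for $y\in[h]\setminus[-h]$.

Fix a chain from $[-h]$ to $[h]$. For $\tau$ between $[0]$ and the step $y$, let $F(\tau,y)$ be the sheaf of stage $\tau$ and charge $-\beta_y$. We show that it is generated by the given $E_x$, by induction on the number of steps between $\tau$ and $y$. If there is none, it is $E_y$.

Otherwise let $x$ be the first step from $\tau$ towards $y$, leading to a stage $\tau_1$. The roots $\beta_x$ and $\beta_y$ belong to the same positive system, so $(-\beta_y,\beta_x)\le1$. Hence $F(\tau,y)$ and $F(\tau_1,y)$ are equal, or are the two ends of a sequence (\ref{s1}). In the latter case $\beta_x+\beta_y=\beta_u$ with $u$ between $x$ and $y$, by convexity, and the middle term is $F(\tau_1,u)\ot V_x$. The induction hypothesis applies. \qed

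\begin{prop}\label{full}
The functor $\Psi$ is an equivalence.
\end{prop}

\proof We have a semiorthogonal decomposition
$$D^b(X)=\big\langle\,\bar E_x\ (x\in[0]\setminus[2-h]),\ \cR_0,\ \bar E_x\ (x\in[h]\setminus[0])\,\big\rangle .$$
Let $K$ be right orthogonal to these $\bar E_x$, and to the $\bar M_x$ of times $-1$ and $0$. We must show that $K=0$. We first reduce to a sheaf, by an argument of Samokhin, see \cite[\S2.1]{BKS}.

Let $\cB\subset D^b(\hX)$ be generated by the $E_x$ of times $1-h$ and $2-h$. The line bundles $\cO_X(c)$ generate $D^b(X)$ as a thick category. So $\iota_*K$ lies in the thick category generated by the sheaves of Lemma \ref{gen}. By Lemma \ref{orth}, those which are not in $\cB$ are left orthogonal to $\cB$. By adjunction, $\iota_*K$ is right orthogonal to them. Hence $\iota_*K\in\cB$.

There is therefore a triangle $U\ra U'\ra\iota_*K$, where $U$ and $U'$ are direct sums of shifts of the $E_x$ of times $1-h$ and $2-h$ respectively. The cohomology sheaves of $U$ have no $\eta$-torsion, so the long exact sequence breaks into short ones. It follows that each cohomology sheaf of $\iota_*K$ lies in $\cB$. Thus the cohomology sheaves of $K$ satisfy the same hypothesis as $K$, and we may suppose that $K$ is a sheaf.

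Consider the triangle
$$K(-1)[1]\ra L\iota^*\iota_*K\ra K .$$
By Serre duality $\RHom_X(K,\bar E_x)=0$ for all $x$ of times $5-3h,\ldots,2-h$. So $K$ is left orthogonal to $(L\iota^*\iota_*K)(-j)$ for $0\le j\le h-2$. Applying the triangle $h-1$ times gives
$$0=\Ext_X^{-1}(K,K)\simeq\Ext_X^{2h-3}(K,K(1-h))\simeq\Hom_X(K,K)^*.$$
Hence $K=0$. \qed

\subsection{Full exceptional sequences}
We can now collect our results.

\begin{theo}\label{tmin}
Let $X$ be minuscule and let $\s$ be a stage. The homogeneous bundles $F^\s(v_\gamma)$, $\gamma\in W\varpi$, form a full strongly exceptional collection on $X$, for any total order refining the usual order on weights.
\end{theo}

\proof They are exceptional by Proposition \ref{exc}. By Corollary \ref{van}, $\Ext^*(F^\s(v_\gamma),F^\s(v_{\gamma'}))=0$ unless $\gamma'-\gamma\in\NN\Phi^+$. The higher Ext groups vanish by Lemma \ref{strong}. The admissible subcategory that they generate contains all the $\cO(c)$, by Proposition \ref{seq}, so it is $D^b(X)$. \qed

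\medskip
In the adjoint case, let $N_1,\ldots,N_r\in\cR_0$ be the images under $\Psi$ of the indecomposable projective objects of $\cH_{-1}$, the simple ones coming first.

\begin{theo}\label{tadj}
Let $X$ be the adjoint variety of type $D_r$, $E_6$, $E_7$ or $E_8$. The bundles
$$\bar E_{i,p}\quad(2-2h<p\le0),$$
ordered by time and followed by $N_1,\ldots,N_r$, form a full strongly exceptional collection of $rh$ homogeneous vector bundles on $X$.

The first $r(h-1)$ terms are the twists of $r$ bundles by $\cO,\ldots,\cO(h-2)$. Their orthogonal is equivalent to the derived category of a Dynkin quiver of the type of $G$.
\end{theo}

\proof Propositions \ref{quiver} and \ref{full} show that the collection is exceptional and full, and that the $N_i$ have no higher extensions between them. Together with $E_{x+2}=E_x(1)$, they also give the last two assertions.

Each $N_i$ is some $\bar M_{j,-1}$, or an extension of some $\bar M_{l,0}$ by $\bigoplus_{j\sim l}\bar M_{j,-1}$. So it is a vector bundle. It is homogeneous, because the spaces $\Ext^1_X(\bar M_{l,0},\bar M_{j,-1})$ are one dimensional, hence $G$-invariant.

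Finally let $y$ have time $q\le0$. Let $F'$ be some $E_x$ of time at least $q$, or some $M_x$ of time $-1$ or $0$. By Lemma \ref{strong} and Lemma \ref{orth}(1),(3), both $\Ext^{>0}(E_y,F')$ and $\Ext^{>0}(E_y,F'(-1))$ vanish. By (\ref{res}), so does $\Ext^{>0}_X(\bar E_y,\bar F')$. The collection is therefore strongly exceptional. \qed

\medskip
A residual category of this form was predicted by Kuznetsov and Smirnov, who obtained it in type $D$ \cite{KS}.

\begin{theo}\label{tflag}
Let $G$ be any simply connected semisimple complex group. The complete flag variety $G/B$ has a full strongly exceptional collection of homogeneous vector bundles.
\end{theo}

\proof Call such a collection {\it good}. Good collections pass to products, so we may suppose that $G$ is simple and argue by induction on the rank.

First, $G/P$ has a good collection for some maximal parabolic $P$. In types $A$ and $C$ take a projective space. In types $B$, $D$ and $G_2$ take a quadric \cite{Ka}. In type $E$ use Theorem \ref{tadj}.

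In type $F_4$ take a smooth hyperplane section $H$ of the Cayley plane. Remove the first block from the strongly exceptional Lefschetz collection of \cite{FM}, and restrict to $H$. By \cite{BKS} the result is a full exceptional collection; the list given there differs from it by a duality, a cyclic rotation and a twist. For two of its members, $\RHom_H(F|_H,F'|_H)$ is the cone of a map $\RHom(F,F'(-1))\ra\RHom(F,F')$, computed on the Cayley plane. Since $F'(-1)$ still belongs to the collection of \cite{FM}, this cone has no cohomology in positive degrees. So the restricted collection is good.

Now let $(F_a)$ be a good collection on $G/P$, and $\pi:G/B\ra G/P$ the projection. The fiber $P/B$ is the complete flag variety of the derived group $L'$ of a Levi factor $L$. By induction it has a good collection $(K_b)$. The center of $L'$ acts on each $K_b$ by scalars, so the action of $L'$ extends to $L$, and then to $P$. Hence $K_b$ extends to a homogeneous bundle on $G/B$.

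For any integers $m_b$, the bundles $\pi^*F_a(m_b)\ot K_b$, ordered first by $b$, form a full exceptional collection \cite{Sa}. For $b<b'$ the complex $R\pi_*(K_b^\vee\ot K_{b'})$ is a vector bundle in degree zero. By Serre vanishing the collection is strongly exceptional when $m_1\ll m_2\ll\cdots$. \qed

\medskip
The same argument applies to any partial flag variety which is a tower of varieties with good collections. We have not proved the conjecture for all $G/P$. For a general node $k$ the algebra $A$ still makes sense, but $R$ is no longer its quotient by one central element, and we know no substitute for the triangle (\ref{res}). A variety such as $E_8/P_4$ is therefore not covered by our method.

\end{document}
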